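# Robust homoclinic tangencies force robust heterodimensional cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bonatti's conjecture that, in the $C^1$ topology, there are no robust homoclinic tangencies without robust heterodimensional cycles. The result holds in every dimension and for every transitive hyperbolic set. The main step is a higher-dimensional extension of Moreira's theorem that surface horseshoes have no $C^1$-robust tangencies.

## 1. Introduction

Let $M$ be a closed manifold. A hyperbolic set $\Lambda$ has a *homoclinic tangency* if $W^u(x)$ and $W^s(y)$ meet non-transversally for some $x,y\in\Lambda$. Two transitive hyperbolic sets with different stable dimensions form a *heterodimensional cycle* if the unstable set of each meets the stable set of the other. Either property is *robust* if it holds for the continuations under all $C^1$-small perturbations.

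All known robust tangencies come with robust heterodimensional cycles. Bonatti conjectured that this is always so; see [Bo] and the discussions in [BCDG, §1] and [BD, §1.3]. The best previous results that I know are the following.

* Moreira [Mo] proved that basic sets of surface diffeomorphisms have no robust tangencies. This is the conjecture in dimension two.
* Bonatti, Crovisier, Díaz and Gourmelon [BCDG] obtained robust cycles from a non-dominated homoclinic class under two further hypotheses. They need an inequality between Lyapunov exponents, and either a second failure of domination or a strong homoclinic intersection.
* Barrientos, Díaz and Pérez [BDP] obtained robust cycles from tangencies of suitable saddles related to a blender or to a horseshoe of large entropy. This covers the examples of robust tangencies due to Simon and Asaoka.

We need no additional hypothesis.

**Theorem A.** *Let $\mathcal U\subset\mathrm{Diff}^1(M)$ be open, and let $(\Lambda_g)_{g\in\mathcal U}$ be the continuation of a transitive hyperbolic set. Suppose that every $\Lambda_g$ has a homoclinic tangency. Then every $g$ in an open and dense subset of $\mathcal U$ has a robust heterodimensional cycle between a transitive hyperbolic set containing $\Lambda_g$ and one whose stable dimension differs by one.*

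Consequently Bonatti's two density conjectures are equivalent. The first says that every diffeomorphism is approximated by hyperbolic ones, by ones with robust tangencies, or by ones with robust heterodimensional cycles [BD, Conjecture 1]. The second omits the tangencies [BCDG, Conjecture 2]. We do not prove these density conjectures.

The main work is to remove tangencies in the cases that [BCDG] leaves open. We say that a hyperbolic set $\Lambda$ has **property (U)** if:

* **(U1)** it has a dominated splitting $E^s\oplus E^c\oplus E^{uu}$ with $E^u=E^c\oplus E^{uu}$ and $\dim E^c=1$;
* **(U2)** $W^{uu}(x)\cap\Lambda=\{x\}$ for every $x\in\Lambda$;
* **(U3)** $W^u_{loc}(x)\cap\Lambda$ is totally disconnected for every $x\in\Lambda$.

We allow $E^{uu}=0$, in which case $W^{uu}(x)=\{x\}$.

**Theorem B.** *Let $(\Lambda_g)_{g\in\mathcal U}$ be the continuation of a hyperbolic set over an open set $\mathcal U$. Suppose that each $\Lambda_g$ has property (U) for $g$ and satisfies one of the following conditions:*

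* *(a) it also has property (U) for $g^{-1}$;*
* *(b) for some $m\ge1$, $\|Dg^m|E^s(x)\|\,\|Dg^m|E^c(x)\|<1$ for all $x\in\Lambda_g$.*

*Then for generic $g\in\mathcal U$ the set $\Lambda_g$ has no homoclinic tangency.*

By Theorem B and Lemma 6.2, a transitive hyperbolic set with one-dimensional unstable bundle that satisfies (b) never has a $C^1$-robust tangency. This is the sectionally dissipative setting, in which Palis and Viana [PV] constructed $C^2$-robust tangencies.

**Method.** We start from the idea that Matheus, Moreira and Pujals [MMP] use for Benedicks–Carleson toy models. They straighten the stable lamination by a $C^1$ perturbation. Then they use the lack of distortion control in the $C^1$ topology, through [Mo], to separate the critical values from the stable Cantor set.

In higher dimension the critical values need not form a regular Cantor set, so [Mo] does not apply. We show instead that they can be made to have box dimension less than one. We separate the stable Cantor set from them by a map with large but controlled distortion. We then realize that map as a product of small perturbations along the forward orbit of the tangency region.

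## 2. Conventions and quoted results

Write $s,u\geq1$ for the stable and unstable dimensions, and $x_g$ for the continuation of $x\in\Lambda$. Put
$$W^s_\varepsilon(x,g)=\{q: d(g^nq,g^nx_g)\le\varepsilon\text{ for all }n\ge0\},$$
and define $W^u_\varepsilon(x,g)$ symmetrically. Stable and unstable sets of $\Lambda$ are unions over its points. Both theorems are local in $\mathcal U$, which we shrink freely. A tangency point never lies in $\Lambda$, and so it is never periodic.

We use standard hyperbolic theory [KH], the variational principle, Ruelle's inequality and Whitney's extension theorem. We also use the following results.

**(Q1)** [BC1] For generic $f$, the homoclinic class $H(Q)$ of each periodic point $Q$ equals its chain recurrence class.

**(Q2)** [BC2] Under (U1) and (U2), $\Lambda$ lies in the interior of a locally invariant $C^1$ submanifold $N$, tangent to $E^s\oplus E^c$ along $\Lambda$. If $f$ is smooth, $N$ can be chosen $C^{1+\alpha}$ for some $\alpha>0$. If $u=1$, we take $N=M$.

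**(Q3)** [BCDG, Theorem 1 and the remark following it, applied to $f^{-1}$] Let $Q$ be a saddle with $u\ge2$ and Lyapunov exponents $\chi_1\le\dots\le\chi_{s+u}$. Assume that $\chi_s+\chi_{s+1}\le0$ and that $H(Q)$ has no dominated splitting $E\oplus F$ with $\dim E=s$. Assume also one of the following:

1. $H(Q)$ has no dominated splitting with $\dim E=s+1$.
2. Arbitrarily close to $f$ there is $g$ with a saddle $R$, homoclinically related to $Q_g$, that has a *strong homoclinic intersection*. This means that its $(u-1)$-dimensional strong unstable manifold meets the stable manifold of its orbit at a point other than $R$.

Then $f$ is approximated by diffeomorphisms $g$ with a robust heterodimensional cycle between a transitive hyperbolic set containing $Q_g$ and one of stable dimension $s+1$.

**(Q4)** [Ka] Let $A$ be a Hölder cocycle of invertible matrices over a transitive subshift of finite type. If all its periodic Lyapunov exponents are at most $-c<0$, then $\|A^n\|\le Ce^{-cn/2}$ uniformly.

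**(Q5)** [Fr] Any sufficiently small change of $Df$ along a periodic orbit is realized by a $C^1$-small perturbation preserving that orbit. The bounds do not depend on the orbit.

## 3. Two lemmas in real variables

Call a compact set $K\subset\mathbb R$ *porous* if there is an integer $p\ge2$ with the following property: whenever a compact interval of length at most $1/p$ is cut into $p$ equal closed pieces, one piece misses $K$. By iteration, the part of $K$ in such an interval $J$ is covered by $(p-1)^j$ intervals of length $p^{-j}|J|$. In particular, $K$ has upper box dimension less than one.

Let $X^\rho$ denote the $\rho$-neighbourhood of $X$, and let $|\cdot|$ denote Lebesgue measure. The next lemma is in the spirit of the bi-Lipschitz embeddings in [MS]. It is essential that $L$ depends on neither $X$ nor $\eta$.

**Lemma 3.1.** *Let $K$ be porous and $0<\delta<1$. There is $L>1$ with the following property. For every bounded $X\subset\mathbb R$ with $|X^\rho|=O(\rho^{1-\delta})$ as $\rho\to0$, and every $\eta>0$, there is a smooth diffeomorphism $\varphi$ of $\mathbb R$ such that*
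$$L^{-1}\le\varphi'\le L,\qquad |\varphi-\mathrm{id}|<\eta,\qquad \varphi(K)\cap X=\emptyset.$$

*Proof.* We may assume that $X$ is compact. Put $A=4p$. Choose $b=p^j$ so large that
$$A(p-1)^j\le \frac b{2A},\qquad 2A<b^{1-\delta},$$
and set $L=Ab$. Fix $r_0>0$ with $Ar_0<\min(\eta,1/p)$, and put $r_n=r_0b^{-n}$.

By porosity, each component of the open $2r_n$-neighbourhood of $K$ has length at most $Ar_n$. Remove length $r_n$ from each of its ends, and call the resulting closed interval a *piece of level $n$*.

These pieces have lengths in $[2r_n,(A-2)r_n]$, are at least $2r_n$ apart, and cover $K^{r_n}$. Each piece of level $n+1$ lies in a piece of level $n$, its parent, at distance at least $r_{n+1}$ from the parent's ends. The covering estimate above shows that a piece has at most $A(p-1)^j$ children.

Fix a large $k$, and let $\mu$ be Lebesgue measure restricted to $X^{r_k}$. We construct increasing piecewise affine homeomorphisms $\varphi_0=\mathrm{id},\varphi_1,\dots,\varphi_k$ with slopes in $[L^{-1},L]$. On each piece $J$ of level $n$, the map $\varphi_n$ will be a translation satisfying
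$$\mu(\varphi_nJ)\le(2A/b)^n|X^{r_k}|.$$

Given $\varphi_n$, place in $\varphi_nJ$ at least $b/A$ intervals of length $Ar_{n+1}$ with disjoint interiors. At least half of them have measure at most $(2A/b)\mu(\varphi_nJ)$. There are enough of these to receive the children of $J$. Translate the children, in order, to the centres of distinct such intervals.

Extend affinely over the rest of $J$, keeping the values of $\varphi_n$ at the ends of $J$. The complementary intervals and their images have lengths in $[r_{n+1},Ar_n]$, so the slopes lie in $[L^{-1},L]$. Outside the pieces of level $n$, keep $\varphi_n$. This defines $\varphi_{n+1}$.

If $\varphi_k(K)$ met $X$, some piece $J$ of level $k$ would satisfy $\mu(\varphi_kJ)\ge2r_k$. But
$$(2A/b)^k|X^{r_k}|\le Cr_0^{-\delta}\,(2A/b^{1-\delta})^k\,r_k=o(r_k).$$
So $\varphi_k(K)\cap X=\emptyset$ for large $k$. Also $|\varphi_k-\mathrm{id}|\le Ar_0<\eta$. Mollifying $\varphi_k$ at a sufficiently small scale gives $\varphi$. ∎

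The second lemma is a form of Yomdin's quantitative Sard theorem [Yo].

**Lemma 3.2.** *Let $r\ge2$ and $0<\rho<1$. Let $\mathcal G$ be a family of maps $[0,1]^u\to\mathbb R^u$ with $C^r$ norms at most $C_0$ and $C^0$ diameter at most $C_0\rho$. Then all their critical values lie in a single closed set of measure at most $C\rho^{1-u/r}$, where $C=C(u,r,C_0)$.*

*Proof.* Divide the cube into subcubes of side $\ell\asymp\rho^{1/r}$. On one subcube, let $P$ be the Taylor polynomial of degree $r-1$ of one member of $\mathcal G$. The Taylor polynomial of any $G\in\mathcal G$ is $O(\rho)$-close to $P$ there. By equivalence of norms on polynomials,
$$|G-P|\le C\rho,\qquad\|DG-DP\|\le C\rho/\ell.$$
The critical points of $G$ in the subcube therefore lie in its subset $Z=\{|\det DP|\le C\rho/\ell\}$. Their images lie within $C\rho$ of $P(Z)$. The area formula gives $|P(Z)|\le C\rho\ell^{u-1}\le C\rho$.

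Thicken $P(Z)$ by $C\rho$, one coordinate at a time. By the Tarski–Seidenberg theorem, the successive sets are semialgebraic of bounded complexity. Each therefore meets every line in a bounded number of intervals. The sets lie in a fixed bounded region, so by Fubini each thickening adds measure $O(\rho)$. Summing over the $\ell^{-u}$ subcubes proves the lemma. ∎

## 4. Geometry of the invariant laminations

In this section $f$ is $C^\infty$ and $\Lambda$ is a hyperbolic set. Fix a small $\varepsilon_0>0$.

A *stable plaque family* is a family of discs $P(y)\subset W^s_{\varepsilon_0}(y)$, indexed by a compact set $Y\subset\Lambda$. We require that, in one smooth chart, they are graphs of maps $D_0\to\mathbb R^u$ that depend $C^1$-continuously on $y$. Here $D_0\subset\mathbb R^s$ is a fixed closed cube centred at $0$.

Two plaques are equal or disjoint, because the set where their graphs agree is open and closed. Unstable plaque families are the stable plaque families of $f^{-1}$. The plaques of a family are uniformly bounded in every $C^r$ norm.

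The regularity part of the next lemma follows the classical argument for codimension-one holonomies; compare [PV, PR].

**Lemma 4.1.** *Assume (U), and fix a stable plaque family. There are a porous set $K$ and a $C^1$ map $v:\mathbb R^s\times\mathbb R\to\mathbb R^u$ such that:*

* *$\tau\mapsto\operatorname{graph}\,v(\cdot,\tau)|_{D_0}$ is a bijection from $K$ onto the set of plaques;*
* *$\partial_\tau v\ne0$ on $D_0\times K$.*

*Proof.* Take $N$ of class $C^{1+\alpha}$ from (Q2). The local stable manifolds of $f|N$ have dimension $s$, so they are those of $f$. Replace $N$ by a backward iterate. Then $W=W^s_{\varepsilon_0}(\Lambda)$ lies in its interior, and $f$ maps a neighbourhood of $W$ in $N$ into $N$. Embed $M$ in a Euclidean space, and let $\mathcal L\subset W$ be the union of the plaques.

*Distortion.* For $p\in W$, let $\nu(p)\in T_pN$ be a unit normal to the stable leaf. It is continuous up to sign. Set
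$$J(p)=|\langle Df\,\nu(p),\nu(fp)\rangle|,\qquad J_n(p)=\prod_{j<n}J(f^jp).$$
The function $J$ is positive and continuous, and it is uniformly Hölder along stable leaves.

Call distinct points $p,q\in\mathcal L$ a *vertical pair* if they have the same coordinate in $D_0$. Put
$$d_j=|f^jq-f^jp|,\qquad h_j=|\langle f^jq-f^jp,\nu(f^jp)\rangle|.$$
The initial chord is uniformly transverse to the stable leaf, and short chords are almost tangent to $N$. Invariance and expansion of unstable cones therefore give constants $r_0>0$ and $\lambda>1$ with the following property. If $d_0,\dots,d_n\le r_0$, then
$$h_j\asymp d_j,\qquad d_j\le C\lambda^{j-n}d_n\qquad(0\le j\le n).\tag{1}$$
Since $N$ is $C^{1+\alpha}$, Taylor's formula gives $h_{j+1}=J(f^jp)h_j(1+O(d_j^\alpha))$. Hence
$$h_n=J_n(p)\,h_0\exp O(d_n^\alpha).\tag{2}$$

*Porosity.* Near $\mathcal L$, the set $\gamma=N\cap(\{0\}\times\mathbb R^u)$ is a one-dimensional $C^1$ manifold. Suppose that $\mathcal L\cap\gamma$ is not porous with respect to arclength. Then there are arcs $I_k$, with lengths tending to zero, such that $A_k=\mathcal L\cap I_k$ is $|I_k|/k$-dense in $I_k$.

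Let $n_k$ be the last time before $\operatorname{diam}f^nA_k$ first exceeds $r_0$. It is finite by (1), and $n_k\to\infty$. For $p,q\in A_k$, equations (1) and (2) give
$$|f^{n_k}q-f^{n_k}p|\asymp J_{n_k}(p)\,|q-p|.$$
Exchanging $p$ and $q$ shows that $J_{n_k}(p)\asymp J_{n_k}(q)$.

Thus $f^{n_k}A_k$ has diameter bounded below, and its points are joined within it by chains with steps $O(1/k)$. A Hausdorff limit of these sets is a nontrivial continuum. It lies in $\Lambda$, since $f^nW$ approaches $\Lambda$. All its backward iterates have diameter at most $r_0$, so it lies in a local unstable manifold. This contradicts (U3).

So $\mathcal L\cap\gamma$ is porous, and in particular nowhere dense. Cover it by the interiors of finitely many disjoint compact arcs of $\gamma$. Parametrize these arcs by arclength on disjoint compact intervals of $\mathbb R$. This identifies $\mathcal L\cap\gamma$ with a porous set $K$.

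For $\tau\in K$, let $v(\cdot,\tau)$ be the map whose graph is the plaque through $\gamma(\tau)$. Both $v$ and $\partial_wv$ are continuous on $D_0\times K$.

*Differentiability in $\tau$.* Let $p,q$ be the points over $w\in D_0$ of two nearby plaques $\tau\neq\tau'$. Let $p',q'$ be the points of those plaques over $0$, with associated quantities $d'_j,h'_j$. For some $\theta<1$,
$$|f^jp-f^jp'|+|f^jq-f^jq'|\le C\theta^j.$$

Let $n$ be the first time that $d_n\ge\theta^{n/2}$; it exists by (1). As $\tau'-\tau\to0$, we have $n\to\infty$ uniformly. Both pairs stay $r_0$-close up to time $n$, and $d_n\asymp\theta^{n/2}$. Their chords at time $n$ differ by $O(\theta^n)=o(d_n)$, so $h_n/h_n'\to1$. By (2),
$$\frac{h_0}{h'_0}=\prod_{j\ge0}\frac{J(f^jp')}{J(f^jp)}+o(1)\tag{3}$$
uniformly. The product converges uniformly to a positive continuous function of $(w,\tau)$.

The vertical vectors in $T_pN$ form a line. Choose a continuous unit vector $\xi(w,\tau)$ on this line, with $\xi(0,\tau)=\gamma'(\tau)$. The chord $q-p$ is asymptotically parallel to $\xi$. Its sign along $\xi$ is that of $\tau'-\tau$, by connectedness of $D_0$. So (3) gives, uniformly,
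$$v(w,\tau')-v(w,\tau)=V(w,\tau)(\tau'-\tau)+o(|\tau'-\tau|),$$
where $V$ is a positive continuous multiple of $\xi$. Whitney's theorem now extends $v$ to a $C^1$ map with $\partial_\tau v=V$ on $D_0\times K$. ∎

Call a family of maps *thin* if, for some $\delta<1$, it is covered by $O(\rho^{-\delta})$ sets of $C^0$ diameter at most $\rho$, as $\rho\to0$. We identify plaques with the maps that define them.

**Lemma 4.2.** *Assume (U) and either (a) or (b). Then every unstable plaque family is thin.*

*Proof.* In case (a), apply Lemma 4.1 to $f^{-1}$. The family is a Lipschitz image of a porous set, so it is thin.

In case (b), replace $m$ by a multiple so that $F=f^m$ contracts $E^s$ and expands $E^u$. Put $a(x)=\|DF|E^s(x)\|$. Ruelle's inequality in $N$ gives
$$h_\mu(F)\le\int\log\|DF|E^c\|\,d\mu$$
for every $F$-invariant probability measure on $\Lambda$. By (b) and the variational principle, $\log a$ has negative pressure for $F|\Lambda$. By continuity of pressure, we can choose $\kappa>0$ and $0<\delta<1$ such that $b=e^\kappa a<1$ and $\delta\log b$ has negative pressure. Write $b_n(x)=\prod_{j=1}^nb(F^{-j}x)$.

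There are $r,C>0$ such that, for $x,x'\in Y$,
$$\max_{0\le j\le n}d(F^{-j}x,F^{-j}x')\le r\quad\Longrightarrow\quad d_{C^0}(P(x),P(x'))\le Cb_n(x).\tag{4}$$
To see this, take points of the two plaques with the same base coordinate. Their chord is uniformly transverse to the unstable leaves. Choose $j_0$ large and then $r$ small. For $j_0\le j\le n$, the $j$-th preimages of both points are then as close as we wish to $F^{-j}x$, and their chord is as close as we wish in direction to $E^s$. So $F$ multiplies the length of that chord by at most $b(F^{-j}x)$. This proves (4).

Given small $\rho$, let $n(x)$ be the first $n$ with $b_n(x)\le\rho$. Then $b_{n(x)}(x)\ge\rho\min b$. In $\{x\in Y:n(x)=n\}$, choose a maximal $r$-separated set $E_n$ for the distance on the left of (4). Negative pressure gives $C,c>0$, independent of $\rho$ and $n$, with
$$\#E_n\,(\rho\min b)^\delta\le\sum_{x\in E_n}b_n(x)^\delta\le Ce^{-cn}.$$
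Thus $\bigcup_nE_n$ has $O(\rho^{-\delta})$ points. By (4), their plaques are $C\rho$-dense in the family. ∎

## 5. Proof of Theorem B

Fix $\varepsilon\ll\varepsilon_0$, uniformly on $\mathcal U$. For each $g$, finitely many unstable plaque families then suffice for every $W^u_\varepsilon(x,g)$ to lie in a plaque.

### Step 1. Localization

Suppose that $g_0\in\mathcal U$ has a tangency. After iterating forward, it is a tangency at a point
$$z\in W^s_{\varepsilon/4}(y_0,g_0)\cap g_0^m(W^u_\varepsilon(\Lambda_{g_0}))$$
for some $m\geq0$. Take a smooth chart centred at $z$ in which the stable leaf is tangent to $\mathbb R^s\times\{0\}$.

Choose small closed centred cubes $D\subset\mathbb R^s$ and $D'\subset\mathbb R^u$, a compact neighbourhood $Y$ of $y_0$ in $\Lambda$, and an open neighbourhood $\mathcal V$ of $g_0$. Put $B=3D\times D'$. We can make these choices so that, for every $g\in\mathcal V$:

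* **(B1)** For $y\in Y$, the set $W^s_\varepsilon(y,g)\cap B$ is the graph of a map $3D\to\operatorname{int}D'$, and it lies in $W^s_{\varepsilon/2}(y,g)$.
* **(B2)** $B$ misses $\Lambda_g$. No point of $B\cap W^s_\varepsilon(\Lambda_g)$ returns to $B$ in positive time. No point of $B\cap g^m(W^u_\varepsilon(\Lambda_g))$ returns to $B$ in negative time.

For (B2), returns after long times are excluded because these orbits approach $\Lambda_g$ uniformly. Returns after bounded times are excluded by shrinking $B$ and $\mathcal V$, since $z$ is not periodic.

Let $P_g(y)$ be the part over $2D$ of the graph in (B1). Let $\mathcal T$ be the set of $g\in\mathcal V$ for which some $P_g(y)$, $y\in Y$, meets some $g^m(W^u_\varepsilon(x,g))$ non-transversally at a point over $D$. By compactness, $\mathcal T$ is closed in $\mathcal V$.

The possible data $(g_0,y_0,z,m)$ form a separable metric space. All data near a given one have their diffeomorphism in the same set $\mathcal T$. So countably many sets $\mathcal T$ cover the diffeomorphisms with a tangency. It suffices to prove that each $\mathcal T$ has empty interior.

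Fix a $C^\infty$ diffeomorphism $f\in\mathcal V$ and a small $\varepsilon_1>0$. We will find $\Theta$, at $C^1$ distance $O(\varepsilon_1)$ from the identity, such that $f\circ\Theta\in\mathcal V\setminus\mathcal T$.

### Step 2. Choice of constants

Apply Lemma 4.1 to the plaques $P_f(y)$, $y\in Y$, to obtain $K$ and $v$. The map $\Psi(w,\tau)=(w,v(w,\tau))$ is injective and immersive on $2D\times K$. It is therefore a $C^1$ embedding on a neighbourhood of that set. Put $\mathcal L=\Psi(2D\times K)$.

Parametrize the $f^m$-images of the unstable plaques. Subdivide their domains into small cubes of a fixed size, and keep the pieces whose images meet $B$. After rescaling, this gives a family $\mathcal S$ of embeddings
$$\sigma=(\sigma_1,\sigma_2):[0,1]^u\to\mathbb R^s\times\mathbb R^u.$$
It is bounded in every $C^r$ norm. By Lemma 4.2, it is thin with some exponent $\delta\in(0,1)$.

Fix $\delta'\in(\delta,1)$, and let $L$ be the constant that Lemma 3.1 gives for $K$ and $\delta'$. Fix $n$ with $L/n<\varepsilon_1$.

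By (B2), the compact sets $f^j\mathcal L$, $j\ge0$, are pairwise disjoint. Choose an open set $O$ with $\mathcal L\subset O\subset B$ such that $O,fO,\dots,f^nO$ are pairwise disjoint.

### Step 3. A smooth family with few critical parameters

Take a smooth map $v_0$ that is $C^1$-close to $v$ near $2D\times K$. Take a compact interval $I$ containing $K$ in its interior. For $a\in\mathbb R^u$, let $X_a$ be the set of $\tau\in I$ such that some $\sigma\in\mathcal S$ meets the graph of $v_0(\cdot,\tau)+a$ non-transversally.

Equivalently, $\tau\in X_a$ when $a$ is a critical value of one of the maps
$$G_{\sigma,\tau}=\sigma_2-v_0(\sigma_1,\tau),\qquad\sigma\in\mathcal S.$$

Choose $r$ with $\delta+u/r<\delta'$. For $\rho=2^{-k}$, divide $I$ into $O(\rho^{-1})$ intervals of length at most $\rho$. Let $n_\rho(a)$ be the number of these intervals that meet $X_a$.

By thinness and Lemma 3.2, the values of $a$ for which $X_a$ meets a given interval lie in a closed set of measure $O(\rho^{-\delta}\rho^{1-u/r})$. So $n_\rho$ is bounded by a function with integral $O(\rho^{-\delta-u/r})$. By Markov's inequality and Borel–Cantelli, almost every $a$ satisfies $n_\rho(a)\le\rho^{-\delta'}$ for all large $k$.

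Choose such an $a$ very small, and set
$$X=X_a,\qquad\widetilde\Psi(w,\tau)=(w,v_0(w,\tau)+a).$$
Then $|X^\rho|=O(\rho^{1-\delta'})$.

The map $\widetilde\Psi$ can be made arbitrarily $C^1$-close to $\Psi$ after $n$ and $O$ have been fixed. In particular, it embeds a neighbourhood $\Omega$ of $2D\times K$ into $O$.

Let $R$ be a $C^1$ left inverse of $\Psi$, defined near $\mathcal L$. Let $\beta$ be a cutoff function equal to $1$ near $\mathcal L$, supported in $O$ and in the domain of $R$. Neither depends on $\widetilde\Psi$. The formula
$$\Xi^{-1}(q)=q+\beta(q)(\widetilde\Psi-\Psi)(R(q))$$
defines a diffeomorphism $\Xi$, supported in $O$, such that
$$\Xi\circ\widetilde\Psi=\Psi\quad\text{on }2D\times K.\tag{5}$$
We take $\widetilde\Psi$ so close to $\Psi$ that:

* $\Theta_n=f^n\Xi f^{-n}$ is $\varepsilon_1$-close to the identity in the $C^1$ topology;
* $f^j\widetilde\Psi$ is $\varepsilon/4$-close to $f^j\Psi$ on $2D\times K$ for $0\le j\le n$.

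### Step 4. The perturbation

For small $\eta>0$, Lemma 3.1 gives $\varphi$ with $\varphi(K)\subset I\setminus X$. Define
$$\psi_j=\mathrm{id}+\tfrac jn(\varphi^{-1}-\mathrm{id})\quad(0\le j\le n),\qquad\phi_j=\psi_{j+1}\circ\psi_j^{-1}\quad(0\le j<n).$$
Then
$$\phi_{n-1}\circ\dots\circ\phi_0=\varphi^{-1},\qquad|\phi_j-\mathrm{id}|\le\eta,\qquad|\phi_j'-1|\le L/n.$$
The last bound follows from $|t-1|/\min(1,t)\le L$ for $t\in[L^{-1},L]$.

For $0\le j<n$, consider the smooth submanifold $S_j=f^j\widetilde\Psi(\Omega)$ and its coordinate function $\tau$. Extend that function by nearest-point projection to a function $t_j$ on a neighbourhood of $A_j=f^j\widetilde\Psi(2D\times K)$ in $M$.

The vector field $e_j=\nabla t_j/|\nabla t_j|^2$ is tangent to $S_j$ along $S_j$. Its local flow $\Phi^j$ increases $t_j$ at unit speed. Choose a cutoff function $\beta_j$, equal to $1$ near $A_j$ and supported in $f^jO$ and in the domain of $t_j$. None of these objects depends on $\eta$. Set
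$$\Theta_j(q)=\Phi^j_{\,\beta_j(q)\,(\phi_j-\mathrm{id})(t_j(q))}(q).$$
As $\eta\to0$, the map $\Theta_j$ converges uniformly to the identity, and in charts
$$D\Theta_j=\mathrm{Id}+\beta_j\,(\phi_j'\circ t_j-1)\,e_j\otimes dt_j+O(\eta).$$
The operator $e_j\otimes dt_j$ is an orthogonal projection, so it has norm one, however much $f^j$ distorts. For small $\eta$, therefore, $\Theta_j$ is a diffeomorphism at $C^1$ distance $O(\varepsilon_1)$ from the identity. The implied constant does not depend on $n$.

Near $A_j$, the map $\Theta_j$ preserves $S_j$ and changes the coordinate $\tau$ to $\phi_j(\tau)$.

The maps $\Theta_0,\dots,\Theta_n$ have disjoint supports. Let $\Theta$ be their product, and put $g=f\circ\Theta$. For small $\varepsilon_1$, we have $g\in\mathcal V$. Moreover, $g=f$ near $\Lambda_f$, so $x_g=x_f$ for every $x\in\Lambda$. Finally, $g^jO=f^jO$ for $0\le j\le n$.

### Step 5. The tangencies have disappeared

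*Stable plaques.* Write $P_f(y)=\Psi(2D\times\{\tau\})$. Take $w\in D$, and put $q=\widetilde\Psi(w,\varphi(\tau))$. By construction,
$$g^nq=f^n\widetilde\Psi(w',\tau)\qquad\text{with }w'=w+O(\eta)\in2D.$$
By (5), $g^{n+1}q=f^{n+1}\Psi(w',\tau)$.

By (B2) for $f$, the forward $f$-orbit of this last point avoids $O\cup\dots\cup f^nO$. So it is also its $g$-orbit. For small $\eta$, the entire forward $g$-orbit of $q$ thus stays within $\varepsilon/2$ of the $f$-orbit of $\Psi(w',\tau)$. Hence $q\in W^s_\varepsilon(y,g)\cap B$. By (B1),
$$\text{the part of }P_g(y)\text{ over }D\text{ is }\widetilde\Psi(D\times\{\varphi(\tau)\}).\tag{6}$$

*Unstable plaques.* Let $q\in B\cap g^m(W^u_\varepsilon(x,g))$. Suppose that $g^{-k}q\in f^jO=g^jO$ for some $k\ge1$ and $0\le j\le n$. Then $g^{-k-j}q\in B$, contradicting (B2) for $g$.

So the backward orbit of $q$, and the derivatives along it, are the same for $f$ and $g$. It follows that $q\in f^m(W^u_\varepsilon(x,f))$, and that the two unstable manifolds have the same tangent space at $q$.

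If $g$ belonged to $\mathcal T$, then by (6) some $\sigma\in\mathcal S$ would meet $\widetilde\Psi(D\times\{\varphi(\tau)\})$ non-transversally, with $\tau\in K$. This would give $\varphi(\tau)\in X$, which is false. So $g\notin\mathcal T$, and Theorem B is proved. ∎

## 6. Strong connections

Call a hyperbolic set *coded* if it is the image of a transitive subshift of finite type under a Hölder semiconjugacy.

Every chain transitive hyperbolic set lies in a coded one. Indeed, take a sufficiently dense finite subset, form the subshift of sufficiently fine pseudo-orbits through it, and apply shadowing. Continuations of coded sets are coded. A coded set is transitive and has arbitrarily dense periodic orbits, all homoclinically related to each other.

The next lemma turns an arbitrary strong connection into a periodic one. Intermediate value arguments of this kind also appear in [CP].

**Lemma 6.1.** *Let $\Lambda$ be a coded set for $f$ satisfying (U1), with $u\ge2$. Suppose that $x\in\Lambda$ and that $y\in W^{uu}(x)\cap W^s(\Lambda)$ is different from $x$. Then there is $g$, arbitrarily $C^1$-close to $f$, such that some periodic point of $\Lambda_g$ has a strong homoclinic intersection.*

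*Proof.* **Case 1: $y\notin\Lambda$.** Choose $x'\in\Lambda$ with $y\in W^s(x')$. Fix a small closed ball around $y$ that misses $\Lambda$ and the rest of the orbit of $y$. Take a periodic point $R\in\Lambda$ very close to $x$ whose orbit also passes very close to $x'$.

There are points $y_1\in W^{uu}(R)$ and $y_2\in W^s(\operatorname{orb}R)$ as close to $y$ as we wish. The strict past of $y_1$ and the strict future of $y_2$ avoid the ball. Take $g=f\circ\Theta$, where $\Theta$ is close to the identity, is supported in the ball, and sends $y_1$ to $y_2$.

**Case 2: $y\in\Lambda$.**

*Choice of a scale.* Along a subsequence, the backward iterates of $x$ and $y$ give points $x_k,y_k\in\Lambda$ converging to some $p$, and numbers $\ell_k\to0$, such that
$$(y_k-x_k)/\ell_k\to w\in E^{uu}(p)\setminus\{0\}.\tag{7}$$
Here we use a chart centred at $p$. We claim that, keeping (7), we can also arrange for some $c>0$ that
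$$\liminf_k\frac{d(f^jx_k,y_k)}{\ell_k}>c\quad(j\in\mathbb Z),\qquad\liminf_k\frac{d(f^jy_k,y_k)}{\ell_k}>c\quad(j\ne0).\tag{8}$$

This is immediate if $p$ is not periodic. Otherwise, let $A$ be the derivative of the return map at $p$. If $|x_k|/\ell_k\to\infty$, then (8) holds because $A^j-\mathrm{Id}$ is invertible for $j\ne0$.

In the remaining case, pass to a subsequence with $x_k/\ell_k\to a$ and $y_k/\ell_k\to b$. Exchanging the sequences if needed, assume that $b\ne0$. Orbits of the hyperbolic linear map $A$ accumulate only at $0$. So (8) holds unless $b=A^ja$ for some $j\neq0$.

If $b=A^ja$, then $(A^j-\mathrm{Id})a=w$, so $a,b\in E^{uu}(p)$. We then replace $x_k$ by $p$ and $w$ by $b$. Both (7) and (8) now hold, which proves the claim.

Choose periodic points $R_k\in\Lambda$ with $R_k=x_k+o(\ell_k)$ whose orbits contain points $R_k^*=y_k+o(\ell_k)$. Let $z_k$ be the intersection of $W^u_{loc}(R_k)$ with $W^s_{loc}(R_k^*)$. Since $w\in E^u(p)$, we have $z_k=y_k+o(\ell_k)$. So (7) and (8) hold for the pairs $(R_k,z_k)$.

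For large $k$, both points belong to the hyperbolic maximal invariant set of a fixed small neighbourhood of $\Lambda$. Continuations of points of that set move by at most $C\,d_{C^0}(f,g)$.

*The perturbation.* Let $e$ be a unit vector in $E^c(p)$. Let $\beta$ be a bump function supported in the ball of radius $1/2$ and equal to $1$ on the ball of radius $1/4$. For $t\in[-1,1]$, set
$$\Theta_{k,t}(q)=q+t\kappa\ell_k\,\beta\!\left(\frac{q-z_k}{c\ell_k}\right)e,\qquad g=g_{k,t}=f\circ\Theta_{k,t}.$$
Fix $\kappa>0$ so small that all these maps lie in a prescribed small neighbourhood of $f$, and that continuations move by less than $c\ell_k/4$. Let $R_{k,t}$ and $z_{k,t}$ be the continuations of $R_k$ and $z_k$.

Fix any bounded range of times. By (8), for large $k$ the only visit of these two orbits to the support in that range is that of $z_{k,t}$ at time zero. At that visit the bump function equals $1$.

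For fixed $t$, any limit of $(R_{k,t}-R_k)/\ell_k$ therefore has a bounded full orbit under $Df$. By hyperbolicity it is zero. Similarly, let $\zeta$ be a limit of $(z_{k,t}-z_k)/\ell_k$. Then $\zeta$ has a bounded backward orbit, and $\zeta+t\kappa e$ has a bounded forward orbit. Thus $\zeta\in E^u$ and $\zeta+t\kappa e\in E^s$, which forces $\zeta=-t\kappa e$. For each fixed $j\ge0$, it follows that
$$\frac{g^{-j}z_{k,t}-g^{-j}R_{k,t}}{\ell_k}\longrightarrow Df^{-j}(p)(w-t\kappa e).$$

By domination, we can fix $j$ so large that, for $t=\pm1$, this vector points almost in the direction of $\mp Df^{-j}e$. Local strong unstable discs of $g$ make a uniformly positive angle with that direction. Each has codimension one in its local unstable disc.

So, for large $k$, the point $g^{-j}z_{k,t}$ lies on opposite sides of $W^{uu}_{loc}(g^{-j}R_{k,t})$ in $W^u_{loc}(g^{-j}R_{k,t})$ for $t=1$ and $t=-1$. These objects depend continuously on $t$. Hence $z_{k,t}\in W^{uu}(R_{k,t})$ for some $t$. The point $z_{k,t}$ differs from $R_{k,t}$ and lies in the stable manifold of its orbit. ∎

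**Lemma 6.2.** *Let $\Lambda$ be a transitive hyperbolic set with a homoclinic tangency. Assume (U1), and assume that $W^{uu}(x)\cap W^s(\Lambda)=\{x\}$ for all $x\in\Lambda$. Then $\Lambda$ has property (U).*

*Proof.* Property (U2) is immediate. Take $N$ from (Q2), and write $W^c_r(x)$ for the local unstable curves of $f|N$, of a fixed small size $r$.

If (U3) fails, then $\Lambda\subset N$ contains an open arc $\Gamma$ of one of these curves. Choose a point of $\Lambda$ with dense forward orbit, close to a point of $\Gamma$. Its local stable manifold has codimension one in $N$, so it crosses $\Gamma$ at some point $x'$. Then $\omega(x')=\Lambda$.

For all large $n$, we have $W^c_r(f^nx')\subset f^n\Gamma\subset\Lambda$. Passing to limits gives $W^c_r(x)\subset\Lambda$ for every $x\in\Lambda$.

The strong unstable discs through $W^c_r(x)$ cover a neighbourhood of $x$ in $W^u(x)$ of uniform size. Therefore
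$$W^u(\Lambda)=\bigcup_{x\in\Lambda}W^{uu}(x).$$
The hypothesis now gives $W^u(\Lambda)\cap W^s(\Lambda)=\Lambda$. This contradicts the existence of a tangency. ∎

## 7. Proof of Theorem A

The conclusion is an open condition on $g$. Suppose that it fails throughout a nonempty open set $\mathcal V\subset\mathcal U$. After shrinking $\mathcal V$, enlarge $\Lambda$ to a coded set, still denoted $\Lambda$. It has a tangency for every $g\in\mathcal V$.

Two transitive hyperbolic sets that share a point have a chain transitive union, and so they lie in a common coded set. Hence the conclusion of (Q3) is false for every $g\in\mathcal V$ and every periodic point of $\Lambda_g$. The same holds for $g^{-1}$.

For a periodic point $Q\in\Lambda$, define
$$\Delta(Q,g)=\chi_s(Q_g)+\chi_{s+1}(Q_g).$$
This is continuous in $g$, and it changes sign under time reversal.

**Claim.** *If $\Delta(Q,\cdot)<0$ on a nonempty open set $\mathcal W\subset\mathcal V$, then $\Lambda_g$ has property (U) for every $g$ in some nonempty open subset of $\mathcal W$.*

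*Proof.* If $u=1$, apply Lemma 6.2. Assume that $u\ge2$, and choose $f\in\mathcal W$ as in (Q1). The class $H(Q_f)$ contains $\Lambda_f$ and a tangency point $z$.

This class has no dominated splitting $E\oplus F$ with $\dim E=s$. Indeed, such a splitting would equal $E^s\oplus E^u$ on $\Lambda_f$. The orbit of $z$ approaches $\Lambda_f$, so vectors outside $E(z)$ would grow under forward iteration. Thus $T_zW^s=E(z)$, and likewise $T_zW^u=F(z)$. The intersection at $z$ would be transverse.

Both alternatives in (Q3) must therefore fail. Failure of the first gives a dominated splitting with $\dim E=s+1$. Together with the hyperbolic splitting, it gives (U1) on $\Lambda_f$, and hence on $\Lambda_g$ for all nearby $g$.

Failure of the second gives an open neighbourhood of $f$ in which no periodic point of $\Lambda_g$ has a strong homoclinic intersection. By Lemma 6.1, every $g$ near $f$ then satisfies
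$$W^{uu}(x)\cap W^s(\Lambda_g)=\{x\}\qquad(x\in\Lambda_g).$$
Lemma 6.2 gives (U). ∎

Fix a periodic point $Q\in\Lambda$. By (Q5), $\Delta(Q,\cdot)$ is nonzero somewhere in $\mathcal V$. Reversing time if necessary, assume that it is negative there. The Claim gives a nonempty open set $\mathcal W\subset\mathcal V$ on which (U) holds. There are two cases.

**Case 1: $\Delta(Q',g)>0$ for some periodic $Q'\in\Lambda$ and some $g\in\mathcal W$.** Apply the Claim to the inverses near $g$. It gives a nonempty open subset of $\mathcal W$ on which (a) holds.

**Case 2: $\Delta(Q',g)\le0$ for all periodic $Q'\in\Lambda$ and all $g\in\mathcal W$.** Fix a smooth $f\in\mathcal W$. By (Q5), there is $\kappa>0$ such that we can multiply $Df$ by $e^\kappa$ along any one periodic orbit without leaving $\mathcal W$. This raises $\Delta$ by $2\kappa$. Hence $\Delta(Q',f)\le-2\kappa$ for every periodic $Q'\in\Lambda$.

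Lift the cocycle
$$x\longmapsto\|Df|E^c(x)\|\cdot Df|E^s(x)$$
to the subshift that codes $\Lambda_f$. The bundles are Hölder, and they admit Hölder trivializations over the subshift. All periodic exponents of this cocycle are at most $-2\kappa$. Since $E^c$ is one-dimensional, (Q4) gives (b) for $f$. Condition (b) is $C^1$-open.

In both cases the hypotheses of Theorem B hold on a nonempty open subset of $\mathcal V$. So some $g\in\mathcal V$ has no homoclinic tangency associated with $\Lambda_g$. This contradiction proves Theorem A. ∎
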